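\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\def\CO{{\mathcal O}} \def\CE{{\mathcal E}} \def\CL{{\mathcal L}}
\def\CT{{\mathcal T}} \def\CR{{\mathcal R}}
\def\F{{\mathbb F}} \def\Z{{\mathbb Z}}
\def\Pic{\mathrm{Pic}} \def\End{\mathrm{End}} \def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}} \def\Ind{\mathrm{Ind}} \def\Res{\mathrm{Res}}
\def\Id{\mathrm{Id}} \def\Tr{\mathrm{Tr}} \def\St{\mathrm{St}}
\def\SL{\mathrm{SL}} \def\PSL{\mathrm{PSL}} \def\PGL{\mathrm{PGL}}
\def\ten{\otimes}

\title{Green correspondence and the sources of invertible bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

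\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a block of a finite group over a complete discrete valuation
ring of characteristic zero. We extend the Green correspondence
homomorphism of Linckelmann and Livesey from linear source bimodules to
the whole Picard group of $B$, and prove that the Green correspondent of
an invertible bimodule is invertible exactly when its source is linear.
For this we show that $\Pic(B)=\CL(B)$ for all blocks with a normal
defect group, settling the remaining case $p=2$. We also disprove the
conjecture that Morita equivalences between blocks have endopermutation
sources: the principal $2$-blocks of $S_6$ and
$\mathrm{P\Sigma L}_2(25)$ are Morita equivalent, but not via such a
bimodule. Consequently $\CE(B)$ can have arbitrarily large index in
$\Pic(B)$.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and a complete discrete valuation ring $\CO$ of
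characteristic zero, with maximal ideal $\pi\CO$ and algebraically closed
residue field $k$ of characteristic $p$. The fraction field $K$ is
assumed to contain enough roots of unity for all groups considered.
Modules are finitely generated, and a bimodule is {\it perfect} if it is
projective on each side.

Let $G$ be a finite group and $B$ a block of $\CO G$ with defect group
$P$. The isomorphism classes of invertible $B$-$B$-bimodules form the
Picard group $\Pic(B)$. Those with a trivial, linear or endopermutation
source as $\CO(G\times G)$-modules form subgroups
$$\CT(B)\leq\CL(B)\leq\CE(B)\leq\Pic(B)\ ;$$
see \cite{BKL}. Linckelmann and Livesey proved in
\cite[Theorem 1.1]{LL} that the Green correspondence embeds $\CL(B)$ in
$\CL(C)$ and $\CT(B)$ in $\CT(C)$, where $C$ is the Brauer correspondent
of $B$. Our first result removes the hypothesis on sources.

Suppose that $P\neq1$. Call a perfect bimodule $Z$ {\it negligible} if
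$\frac{|P|}{p}\Id_Z$ factors through a projective bimodule. Write
$X\sim X'$ if $X\oplus Z\cong X'\oplus Z'$ for some negligible $Z$, $Z'$.
Let $\Pic^+(B)$ be the set of isomorphism classes of indecomposable
perfect $B$-$B$-bimodules $X$ such that
$X\ten_BX'\sim B\sim X'\ten_BX$ for some perfect $X'$. By Lemma
\ref{units} this is a group, in which the product of $X_1$ and $X_2$ is
the unique nonnegligible indecomposable summand of $X_1\ten_BX_2$. It
contains $\Pic(B)$ as a subgroup. It also contains every indecomposable
bimodule inducing a stable self-equivalence of Morita type.

\begin{Theorem}\label{green}
Let $B$ be a block of $\CO G$ with a defect group $P\neq1$, let
$N=N_G(P)$, and let $C$ be the Brauer correspondent of $B$ in $\CO N$.
\begin{enumerate}
\item[{\rm (i)}] Every $X$ in $\Pic^+(B)$ has a vertex $Q\leq P\times P$.
We have $N_{G\times G}(Q)\leq N\times N$, and the $N\times N$-Green
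correspondent $f(X)$ of $X$ is independent of the choice of $Q$. The map
$f$ is a group isomorphism
$$\Pic^+(B)\cong\Pic^+(C)\ .$$
In particular, $f$ is an injective homomorphism on all of $\Pic(B)$.
\item[{\rm (ii)}] The bimodule $f(X)$ is invertible if and only if $X$
has a linear source. In particular,
$$\Pic(B)\cap f^{-1}(\Pic(C))=\CL(B)\ .$$
\end{enumerate}
\end{Theorem}

Since $f$ preserves sources, it restricts to the two embeddings of
\cite{LL}. Statement (ii) shows that $\CL(B)$ is, for every block, the
largest subgroup on which the Green correspondence takes values in
$\Pic(C)$.

To prove (i) we show that restriction and induction are mutually inverse
and multiplicative modulo negligible bimodules. Discarding a tensor ideal
in this way goes back to Benson and Carlson \cite{BC}, and Etingof and
Ostrik \cite{EO} combine it with the Green correspondence for tensor
products over $k$. For related results on $p$-permutation equivalences
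see \cite{BP}. The main ingredient of (ii) is the following.

\begin{Theorem}\label{normal}
For every prime $p$ and every block $B$ with a normal defect group, we
have $\Pic(B)=\CL(B)$.
\end{Theorem}

For these blocks the equality $\CE(B)=\CL(B)$ is
\cite[Theorem 1.5]{LL}. Following earlier work of Livesey \cite{Liv},
Livesey and Marchi \cite{LM} proved Theorem \ref{normal} for odd $p$, and
for $p=2$ when $P/[P,P]$ has no direct factor of order $2$. As in
\cite{EL,Liv,LM}, we pass to abelian defect groups and finish with Weiss'
criterion. The new step compares Bockstein operators on two
$\Ext$-algebras.

The question remains which sources occur at all. A folklore conjecture
(see the introductions of \cite{Hu} and \cite{LM}) asserts that every
Morita equivalence between blocks over $\CO$ has an endopermutation
source, so that $\Pic(B)=\CE(B)$ for all $B$. This is false. For an odd
prime power $q$ set
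$$G_q=\PSL_2(q^2)\rtimes\langle\phi\rangle\ ,$$
where $\phi$ is the field automorphism of order $2$, and let $B_q$ be the
principal $2$-block of $\CO G_q$. Write $m_2$ for the $2$-part of an
integer $m$.

\begin{Theorem}\label{counter}
Let $p=2$, and let $q$, $r$ be odd prime powers with
$(q^2-1)_2=(r^2-1)_2=2^n$.
\begin{enumerate}
\item[{\rm (i)}] The blocks $B_q$ and $B_r$ are Morita equivalent over
$\CO$.
\item[{\rm (ii)}] If $q\not\equiv r\pmod 4$, then no bimodule inducing a
Morita equivalence between $B_q$ and $B_r$ has an endopermutation source.
\end{enumerate}
\end{Theorem}

The defect groups are $D_{2^n}\times C_2$, where $D_{2^n}$ is dihedral of
order $2^n$. By Dirichlet's theorem, pairs as in (ii) exist for every
$n\geq3$.

The proof starts from the known Morita equivalence between the principal
blocks of $\PSL_2(q^2)$ and $\PSL_2(r^2)$. We obtain $B_q$ from the first
of these by adjoining a square root of an explicit central unit, and show
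that up to squares this unit depends only on $n$. Graded central units
were used to describe extensions of blocks with abelian defect groups by
Koshitani and K\"ulshammer \cite{KK}. The centraliser of $\phi$, on the
other hand, detects $q$ modulo $4$.

\begin{Example}
The smallest case is $G_3\cong S_6$ and $G_5=\mathrm{P\Sigma L}_2(25)$.
The central characters of the principal blocks take the following values,
and their negatives, on the class sum of $\phi$:
$$(-15,\,5,\,9,\,-3,\,3)\quad\text{for }q=3,\qquad
(65,\,13,\,25,\,5,\,15)\quad\text{for }q=5.$$
The differences are divisible by $8,8,8,8,4$, which is what the proof of
(i) requires. The centralisers of $\phi$ are $C_2\times S_4$ and
$C_2\times S_5$.
\end{Example}

\begin{Corollary}\label{index}
Let $p=2$, let $m\geq1$, and let $B$ be the principal block of
$(S_6)^m\times\mathrm{P\Sigma L}_2(25)$ over $\CO$. Then
$[\Pic(B):\CE(B)]\geq m+1$. If $m\geq2$, then $\CE(B)$ is not normal in
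$\Pic(B)$.
\end{Corollary}

We do not know whether $\Pic(B)=\CE(B)$ for odd $p$. The blocks in
Theorem \ref{counter} have isomorphic defect groups, so they do not decide
whether defect groups are Morita invariants over $\CO$.

\section{Background}

We identify $\CO G$-$\CO H$-bimodules with $\CO(G\times H)$-modules via
$(g,h)x=gxh^{-1}$. We write $X\mid Y$ if $X$ is isomorphic to a direct
summand of $Y$, and we set $X^*=\Hom_\CO(X,\CO)$ and $\bar X=X/\pi X$. In
the first two lemmas, $B$ is a block of $\CO G$ with defect group
$P\neq1$, and negligible bimodules over all group algebras are defined
using the same integer $|P|/p$.

\begin{Lemma}\label{negl}
\begin{enumerate}
\item[{\rm (i)}] Negligible bimodules are closed under direct sums,
direct summands, restriction to subgroups, and tensoring on either side
with perfect bimodules.
\item[{\rm (ii)}] Let $Z$ be a perfect $\CO G$-$\CO H$-bimodule which is
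projective relative to $R\times H$ or to $G\times R$, where $R$ is a
$p$-subgroup with $|R|<|P|$. Then $Z$ is negligible.
\item[{\rm (iii)}] No invertible $B$-$B$-bimodule is negligible.
\end{enumerate}
\end{Lemma}

\begin{proof}
The operations in (i) preserve projective bimodules, whence (i). In (ii)
we may assume by symmetry that $R\leq G$. By Higman's criterion,
$\Id_Z=\Tr_{R\times H}^{G\times H}(\alpha)=\Tr_1^{1\times H}(\gamma)$ for
suitable $\alpha$, $\gamma$. Then
$|R|\Id_Z=\Tr_1^{G\times H}(\gamma\alpha)$ factors through a projective
bimodule.

For (iii) it suffices, by (i), to consider $B$ itself. Let $U$ be a
$B$-lattice affording a character $\chi$ of height zero. If $B$ were
negligible, then $\frac{|P|}{p}\Id_U$ would factor through a projective
module, and so would be of the form $\Tr_1^G(\alpha)$. Taking traces
gives $\frac{|P|}{p}\chi(1)\in|G|\CO$, which is false.
\end{proof}

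By the Krull--Schmidt theorem, $X\sim X'$ if and only if $X$ and $X'$
have the same nonnegligible indecomposable summands, counted with
multiplicity. The $\sim$-classes of perfect $B$-$B$-bimodules form a
monoid under $\ten_B$.

\begin{Lemma}\label{units}
Every unit of this monoid is represented by an indecomposable bimodule,
unique up to isomorphism. Thus its unit group is $\Pic^+(B)$. The inverse
of $X$ in $\Pic^+(B)$ is $X^*$.
\end{Lemma}

\begin{proof}
Suppose that $X\ten_BX'\sim B\sim X'\ten_BX$. By Lemma \ref{negl}, $X$ is
not negligible. If $X=X_1\oplus X_2$, then one of the $X_i\ten_BX'$ is
negligible, because $B$ is indecomposable. Hence so is
$X_i\sim X_i\ten_BX'\ten_BX$. Thus $X$ has exactly one nonnegligible
indecomposable summand.

Now let $X$, $X'$ be indecomposable. Since $B$ is symmetric, the functors
$X\ten_B-$ and $X^*\ten_B-$ are adjoint, and the adjunction maps give
$X\mid X\ten_BX^*\ten_BX$. Tensoring on both sides with $X'$ yields
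$X'\mid X^*$, so $X'\cong X^*$.
\end{proof}

We need three results from the literature.

\begin{Theorem}[{Weiss \cite{We}; for general $\CO$ see
\cite[Theorem 1.2]{MSZ}}]\label{weiss}
Let $R$ be a normal subgroup of a finite $p$-group $Q$, and let $M$ be an
$\CO Q$-lattice. If $M$ is free over $\CO R$ and $M^R$ is a permutation
$\CO(Q/R)$-module, then $M$ is a permutation $\CO Q$-module.
\end{Theorem}

\begin{Theorem}[{Puig \cite[7.6, 7.7.4]{Pu}; see also \cite{PZ}}]
\label{puig}
Suppose that the principal blocks of $\CO G$ and $\CO G'$ are Morita
equivalent via a bimodule with an endopermutation source. Then there is an
isomorphism $\varphi:P\to P'$ of Sylow $p$-subgroups such that, for every
$R\leq P$, the principal blocks of $kC_G(R)$ and $kC_{G'}(\varphi(R))$
are Morita equivalent.
\end{Theorem}

Puig's theorem concerns Brauer pairs of arbitrary blocks. We have
specialised it using Brauer's third main theorem.

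\begin{Proposition}[{cf.\ \cite{Bo,Er,Pl}, \cite[Theorem 1.1]{KL}}]
\label{facts}
Let $p=2$, let $q$ be an odd prime power, and set $2^n=(q^2-1)_2$. Let
$A_q$ be the principal block of $\CO\PSL_2(q^2)$.
\begin{enumerate}
\item[{\rm (i)}] The irreducible characters of $A_q$ are the constituents
of the principal series characters attached to the linear characters
$\lambda$ of $\F_{q^2}^\times/\{\pm1\}$ of $2$-power order. For
$\lambda=1$ they are $1$ and $\St$, of degrees $1$ and $q^2$. For
$\lambda$ of order $2$ they are $\xi_1$ and $\xi_2$, of degree
$(q^2+1)/2$, which are exchanged by $\PGL_2(q^2)$. For $\lambda^2\neq1$
there is one constituent $\chi_\lambda$, of degree $q^2+1$.
\item[{\rm (ii)}] The reductions modulo $2$ of $1$, $\xi_i$, $\St$,
$\chi_\lambda$ have composition lengths $1$, $2$, $3$, $4$, respectively.
\item[{\rm (iii)}] The Morita equivalence class of $A_q$ over $\CO$
depends only on $n$.
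\item[{\rm (iv)}] The principal block of $k\PGL_2(q)$ has Cartan matrix
$$\begin{pmatrix}2^n&2^{n-1}\\2^{n-1}&2^{n-2}+1\end{pmatrix}
\quad\text{or}\quad
\begin{pmatrix}4&2\\2&2^{n-2}+1\end{pmatrix},$$
according as $q\equiv1$ or $q\equiv3\pmod4$.
\end{enumerate}
\end{Proposition}

Statement (iii) goes back to Plesken \cite[Chapter VII]{Pl}. It also
follows by lifting the trivial source Morita equivalences of \cite{KL}
from $k$ to $\CO$.

\section{Bockstein operators and normal defect groups}\label{secnormal}

In this section $G=P\rtimes H$, where $P$ is a $p$-group, $H$ is a
$p'$-group, and $Z=C_H(P)$ is central in $H$. Let $e$ be a primitive
idempotent of $\CO Z$, and let $B$ be the block $\CO Ge$. Set $E=H/Z$ and
$$S=B\ten_{\CO P}\CO\cong\CO He\ .$$
This is a $B$-lattice of rank $|E|$ on which $P$ acts trivially. Let $M$
be an invertible $B$-$B$-bimodule.

\begin{Lemma}\label{ranks}
\begin{enumerate}
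\item[{\rm (i)}] The functor $M\ten_B-$ preserves the ranks of lattices.
\item[{\rm (ii)}] Let $R$ be a normal subgroup of $G$ contained in
$\Phi(P)$. Suppose that $M$ permutes the irreducible characters of $B$
with $R$ in their kernel. Then $B'=\CO(G/R)e$ is a block of the same form
as $B$, and $M'=M\ten_BB'$ is an invertible $B'$-$B'$-bimodule with
$M'\ten_{B'}S\cong M\ten_BS$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The projective cover of a simple $\bar B$-module $T$ has dimension
$|P|\dim_kT$. Hence the dimensions of the simple modules form a positive
eigenvector of the Cartan matrix. This matrix is nonnegative and
irreducible, so by the Perron--Frobenius theorem such an eigenvector is
unique up to scalars. As $M$ permutes the simple modules and preserves
Cartan invariants, it preserves their dimensions. This proves (i).

In (ii), $E$ acts faithfully on $P/R$ by coprime action. Identify $B'$
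with $B\epsilon$, where $\epsilon=|R|^{-1}\sum_{u\in R}u$. The hypothesis
says that $\epsilon x=x\epsilon$ for all $x\in K\ten_\CO M$. Thus
$M'\cong M\epsilon\cong B'\ten_BM$. The same holds for $M^*$, so
$M^*\epsilon$ is an inverse of $M'$.
\end{proof}

Let $a\in\pi\CO$ be a divisor of $p$, and let $\kappa$ be the image of
$p/a$ in $k$. Let $W$ be a $B$-lattice such that $P$ acts trivially on
$W/aW$. Consider the graded algebra
$$\CR(W)=\Ext^*_{\bar B}(\bar W,\bar W)
=\big(H^*(P,k)\ten_k\End_k(\bar W)\big)^E\ .$$
Write the action of $u\in P$ on $W$ as $1+a\hat\theta(u)$. The reduction
of $\hat\theta$ is an $E$-equivariant homomorphism $\theta_W$ from $P$ to
the additive group $\End_k(\bar W)$. Thus
$\theta_W=\sum_jx_j\ten\theta_j\in\CR^1(W)$, where the $x_j$ form a basis
of $H^1(P,k)$. Let $\beta$ be the $k$-linear extension of the Bockstein
operator on $H^*(P,\F_p)$. Define an operator $d_W$ on $\CR(W)$ by
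restricting the map
\begin{equation}\label{dW}
\xi\ten\gamma\ \mapsto\
\kappa\,\beta(\xi)\ten\gamma+\sum_jx_j\xi\ten[\theta_j,\gamma]\ .
\end{equation}

\begin{Lemma}\label{bock}
Set $W'=M\ten_BW$, and suppose that $P$ also acts trivially on $W'/aW'$.
Then the isomorphism of graded algebras $\sigma:\CR(W)\to\CR(W')$ induced
by $M$ satisfies $\sigma\circ d_W=d_{W'}\circ\sigma$.
\end{Lemma}

\begin{proof}
We have $\CR^i(W)=\Ext^i_B(W,\bar W)$ and
$$\Ext^i_B(W,W/aW)=
\big(H^i(P,\F_p)\ten_{\F_p}\End_\CO(W)/a\End_\CO(W)\big)^E\ .$$
Since $|E|$ is prime to $p$, the reduction map $\rho$ from this group to
$\CR^i(W)$ is surjective. Let $\delta$ be the connecting map from the
same group to $\CR^{i+1}(W)$ given by the exact sequence
$$0\to\bar W\xrightarrow{\ a\ }W/a\pi W\to W/aW\to0\ .$$
Both $\rho$ and $\delta$ commute with $\CO$-linear Morita equivalences,
so it suffices to show that $\delta=d_W\circ\rho$.

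Let $\hat\xi:P^i\to\Z$ lift an $\F_p$-valued cocycle $\xi$, and let
$\gamma\in\End_\CO(W)$. The coboundary of $\hat\xi\gamma$ has at
$(u_0,\ldots,u_i)$ the value
$$(\partial\hat\xi)(u_0,\ldots,u_i)\,\gamma+
\hat\xi(u_1,\ldots,u_i)\,(u_0\gamma u_0^{-1}-\gamma)\ .$$
Here $p^{-1}\partial\hat\xi$ represents $\beta(\xi)$, and
$u_0\gamma u_0^{-1}-\gamma\equiv a[\hat\theta(u_0),\gamma]$ modulo $a^2$.
Dividing by $a$ and reducing modulo $\pi$ gives (\ref{dW}).
\end{proof}

\begin{Remark}\label{eval}
Let $V$ be a faithful $kE$-module and $k[V]$ its algebra of polynomial
functions. Then $(k[V]\ten_k\End_k(\bar W))^E$ consists of the
equivariant polynomial maps $V\to\End_k(\bar W)$. Interpolating on an
orbit and averaging over $E$ shows that the evaluation map
$\mathrm{ev}_v$ at $v\in V$ has image $\End_k(\bar W)^{E_v}$, where $E_v$
is the stabiliser of $v$. In particular, $\mathrm{ev}_v$ is surjective
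for $v$ in the dense open set $V^\circ=\{v\in V\mid E_v=1\}$.
\end{Remark}

\begin{Proposition}\label{trivial}
Set $U=M\ten_BS$. If every element of $P$ has determinant $1$ on $U$,
then $P$ acts trivially on $U$.
\end{Proposition}

\begin{proof}
Take a counterexample with $|P|$ minimal. The irreducible characters with
$[P,P]$ in their kernel are those of degree prime to $p$. By Lemma
\ref{ranks} and minimality, $P$ is abelian.

Let $a\CO\neq0$ be the smallest ideal such that $P$ acts trivially on
$U/aU$. Since $\bar S$ is semisimple, so is $\bar U$, and hence
$a\in\pi\CO$. Some element of $P$ has a primitive $p$-th root of unity
$\zeta$ as an eigenvalue on $U$, so $a$ divides $\zeta-1$. Thus $a$
divides $p$. Moreover, either $\kappa=0$, or $p=2$ and we may take $a=2$.

The homomorphism $\theta=\theta_U$ is nonzero by the choice of $a$. Its
values have trace zero by the hypothesis on determinants. As
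$\dim_k\bar U=|E|$ is prime to $p$, they are not all scalar. We obtain a
contradiction by showing that they are. Note that $\theta_S=0$, and let
$\sigma:\CR(S)\to\CR(U)$ be as in Lemma \ref{bock}.

\smallskip
{\it Step 1: the case $\kappa=0$.} Here $d_S=0$, so $d_U=0$. The image of
$H^2(P,\Z)$ generates a polynomial subalgebra $R_0$ of $H^*(P,k)$, namely
the symmetric algebra of $k\ten_\Z\Hom(P,\mathbb Q/\Z)$. The
multiplication map $H^1(P,k)\ten_kR_0\to H^*(P,k)$ is injective. Both
facts follow from the cyclic case and the K\"unneth formula. By
(\ref{dW}), each $\theta_j$ therefore commutes with
$(R_0\ten_k\End_k(\bar U))^E$. Since $E$ acts faithfully on $R_0$, Remark
\ref{eval} shows that each $\theta_j$ is scalar.

\smallskip
{\it Step 2: if $p=a=2$, then $P$ is elementary abelian.} An irreducible
character of $B$ with $\Phi(P)$ in its kernel occurs in
$W=B\ten_{\CO P}\CO_\lambda$ for some $\lambda:P\to\{\pm1\}$. Since
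$W/2W\cong S/2S$, every $u\in P$ acts on $M\ten_BW$ as the identity
modulo $2$. Then $u^2$ acts as the identity modulo $4$. A root of unity
congruent to $1$ modulo $4$ equals $1$, so $u^2$ acts trivially. Thus
Lemma \ref{ranks}\,(ii) applies with $R=\Phi(P)$, and $\Phi(P)=1$ by
minimality.

From now on $R=H^*(P,k)=k[V]$, where $V=k\ten_{\F_2}P$. The space $\bar S$
is the direct sum of the lines $khe$, indexed by the elements $g=hZ$ of
$E$. Let $\varepsilon_g$ be the corresponding projections. They are
permuted regularly by $E$. Hence
$$\iota:R\to\CR(S),\qquad\iota(x)=\sum_{g\in E}{}^gx\ten\varepsilon_g\ ,$$
is a homomorphism of graded algebras with $d_S\circ\iota=\iota\circ\beta$.
Set $\psi=\sigma\circ\iota$, and for $v\in V^\circ$ set
$T_v=\mathrm{ev}_v(\psi(R))$.

\smallskip
{\it Step 3: $T_v$ is the algebra of all diagonal matrices in some basis
of $\bar U$, and $T_v$ and $\CR^0(U)$ generate $\End_k(\bar U)$.} The
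surjection $\mathrm{ev}_v\circ\sigma$ sends the central subalgebra $R^E$
of $\CR(S)$ to scalars. So it kills the ideal $\mathfrak m$ of $R^E$
consisting of the invariants vanishing at some point $w\in V$.

If $y\in\CR(S)$ vanishes at $w$, then the nonleading coefficients of its
characteristic polynomial lie in $\mathfrak m$. By the Cayley--Hamilton
theorem, $\mathrm{ev}_v(\sigma(y))$ is nilpotent. A matrix algebra has no
nonzero nil ideal, so
$\mathrm{ev}_v\circ\sigma=\tau\circ\mathrm{ev}_w$ for a surjective
homomorphism $\tau:\End_k(\bar S)^{E_w}\to\End_k(\bar U)$. Comparing
dimensions shows that $\tau$ is bijective and that $E_w$ fixes every
$\varepsilon_g$. Thus $E_w=1$, and
$\mathrm{ev}_w(\iota(R))=\bigoplus_gk\varepsilon_g$. This algebra and the
right multiplications by elements of $H$, which lie in $\CR^0(S)$,
generate $\End_k(\bar S)$. Applying $\tau$ proves the claim.

\smallskip
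{\it Step 4: $T_v$ is independent of $v$.} The trace form of
$\End_k(\bar U)$ is nondegenerate on $T_v$. Let $\Pi_v$ be the orthogonal
projection onto $T_v$. Given $v_0\in V^\circ$, choose $|E|$ elements of
$\psi(R)$ whose values at $v_0$ form a basis of $T_{v_0}$. Their Gram
matrix is invertible on an open neighbourhood of $v_0$, and there their
values form a basis of $T_v$. Hence $v\mapsto\Pi_v$ is a regular map on
$V^\circ$.

An element $g\neq1$ of $E$ has odd order, so it has no nontrivial fixed
point on $[P,g]\neq1$, and therefore $|[P,g]|\geq4$. Thus
$V\setminus V^\circ$ has codimension at least $2$, and $\Pi$ extends to a
polynomial map on $V$. Since $\psi$ is graded, $\Pi_{cv}=\Pi_v$ for all
$c\in k^\times$. So $\Pi$ is constant.

\smallskip
{\it Step 5: conclusion.} Write $T=T_v$, so that
$\psi(R)\subseteq R\ten_kT$. For $x\in R$, Lemma \ref{bock} gives
$d_U(\psi(x))=\psi(\beta(x))$, that is,
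$$[\theta,\psi(x)]=\psi(\beta(x))-(\beta\ten\Id)(\psi(x))\in R\ten_kT\ .$$
Thus $[\theta(v),T]\subseteq T$ for $v\in V^\circ$. A commutator with a
diagonal matrix has zero diagonal, so $\theta(v)$ centralises $T$. Since
$d_S$ vanishes in degree zero, so does $d_U$, and hence $\theta(v)$
centralises $\CR^0(U)$. By Step 3, $\theta(v)$ is scalar for all
$v\in V^\circ$, and by density for all $v\in V$. This is the required
contradiction.
\end{proof}

\section{Field automorphisms and central units}\label{secfield}

In this section $p=2$ and $q$ is an odd prime power. Set $F=\F_{q^2}$ and
$H_q=\PSL_2(F)$, and keep the notation of Proposition \ref{facts}. Let
$s=\pm q$, with the sign chosen so that $s\equiv1\pmod4$.

The group $\tilde G=\SL_2(F)\rtimes\langle\phi\rangle$ acts semilinearly
on $F^2$, and $G_q=\tilde G/\{\pm1\}$. Let $\mathcal I$ be the set of
involutions in $\tilde G\setminus\SL_2(F)$. It is stable under
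conjugation and under multiplication by $-1$. Let $t_q\in Z(\CO G_q)$ be
the sum of the elements in the image of $\mathcal I$ in $G_q$. Then
$t_q^2\in Z(\CO H_q)$.

\begin{Proposition}\label{values}
For a suitable numbering of $\xi_1$, $\xi_2$, the element $t_q^2$ acts in
the irreducible representation of $A_q$ with character $\chi$ as the
scalar $w_\chi(s)^2$, where $w_\chi(s)$ is the following odd integer:
$$\begin{array}{c|ccccc}
\chi&1&\St&\xi_1&\xi_2&\chi_\lambda\\ \hline
w_\chi(s)&s(s^2+1)/2&(s^2+1)/2&s^2&s&s(s+1)/2
\end{array}$$
\end{Proposition}

\begin{proof}
Let $\Omega$ be the permutation $KG_q$-module with basis $[v]=[-v]$, for
$0\neq v\in F^2$. For $x\in F^\times$ define $KH_q$-endomorphisms of
$\Omega$ by
$$m_x[v]=[xv],\qquad J[v]=\sum_{\det(v,w)=1}[w],\qquad
\Sigma_\pm=\sum_{x^{q\pm1}=1}m_x\ .$$
We have $Jm_x=m_{x^{-1}}J$. Let $\Omega_\lambda$ be the subspace on which
each $m_x$ acts as $\lambda(x)$. It affords the principal series
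character attached to $\lambda$.

The set $\mathcal I$ consists of the elements $g\phi$ with
$\phi(g)=g^{-1}$, that is,
$$g=\begin{pmatrix}x&y\\z&x^q\end{pmatrix},\qquad
y^q=-y,\quad z^q=-z,\quad x^{q+1}-yz=1\ .$$
Fix $j\in F^\times$ with $j^q=-j$, so that $y,z\in j\F_q$. If $z=0$, then
$x^{q+1}=1$ and there are $q$ choices for $y$. If $z\neq0$, then $x$ is
arbitrary and $y$ is determined. The element $g\phi$ sends $v=(1,0)^T$ to
$w=(x,z)^T$, and $\det(v,w)=z$. Hence the identity
\begin{equation}\label{tq}
2t_q=q\,\Sigma_++\Sigma_-m_jJ
\end{equation}
holds on $[v]$. It holds on all of $\Omega$ because $H_q$ is transitive
on the basis.

Given nonzero $v$, $u$, the equations $\det(v,w)=\det(w,u)=1$ have one
solution $w$ if $u\notin Fv$, have $q^2$ solutions if $u=-v$, and have
none otherwise. Thus $J^2[v]=q^2[v]+\sum_{u\notin Fv}[u]$. The last sum
depends only on the line $Fv$, so $J^2=q^2$ on $\Omega_\lambda$ whenever
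$\lambda\neq1$.

The $(q+1)$-th and $(q-1)$-th roots of unity generate the subgroup of
index $2$ in $F^\times$. Hence for $\lambda^2=1$, equation (\ref{tq})
becomes
$$2t_q=q(q+1)+(q-1)\lambda(j)J\quad\text{on }\Omega_\lambda\ .$$
The space $\Omega_1$ is the permutation module on the lines of $F^2$, and
$J$ sends a line to the sum of all other lines. So $J$ acts as $q^2$ on
$1$ and as $-1$ on $\St$. This gives the first two entries. For $\lambda$
of order $2$, the matrix of $J$ in the natural basis of $\Omega_\lambda$
indexed by lines has zero diagonal. So $J$ acts as $q$ on one constituent
and as $-q$ on the other, and $t_q$ acts on the two constituents as $q^2$
and $q$.

Finally, let $\lambda$ have $2$-power order, with $\lambda(-1)=1$ and
$\lambda^2\neq1$. One of the two groups of roots of unity above has twice
odd order. The character $\lambda$ is trivial on that group, and hence
nontrivial on the other. If $q\equiv1\pmod4$, then (\ref{tq}) gives
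$2t_q=q(q+1)$ on $\Omega_\lambda\oplus\Omega_{\lambda^{-1}}$. If
$q\equiv3\pmod4$, it gives $2t_q=(q-1)m_jJ$ there, and
$(m_jJ)^2=J^2=q^2$. In both cases $t_q^2$ acts as $(s(s+1)/2)^2$.
\end{proof}

\begin{Lemma}\label{cent}
Let $y$ be an involution in $G_q$. If $y\in H_q$, then $C_{G_q}(y)$ has a
normal $2$-complement. Otherwise $C_{G_q}(y)\cong C_2\times\PGL_2(q)$.
\end{Lemma}

\begin{proof}
If $y\in H_q$, then $C_{H_q}(y)$ is dihedral and has index at most $2$ in
$C_{G_q}(y)$. This gives the first statement.

Let $y=g\phi$ with $g\in H_q$, and extend $\phi$ to the $q$-power
Frobenius map of the algebraic group $\PGL_2$. By Lang's theorem,
$g=h^{-1}\phi(h)$ for some $h$. As $1=g\phi(g)=h^{-1}\phi^2(h)$, we have
$h\in\PGL_2(F)$, and $y=h^{-1}\phi h$. The group $G_q$ has index $2$ in
$\PGL_2(F)\rtimes\langle\phi\rangle$, so it is normalised by $h$. Hence
$C_{G_q}(y)\cong C_{G_q}(\phi)$. The fixed point group of $\phi$ on
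$\PGL_2(F)$ is $\PGL_2(q)$. It lies in $H_q$, since every element of
$\F_q$ is a square in $F$.
\end{proof}

In particular, $C_{G_q}(\phi)$ contains a Sylow $2$-subgroup of $G_q$,
isomorphic to $D_{2^n}\times C_2$.

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{normal}]
A block with a normal defect group is source algebra equivalent to one of
the form considered in Section \ref{secnormal}; see \cite{Ku} and
\cite[Theorem 6.14.1]{Li}. By \cite[Lemma 2.8]{BKL}, such an equivalence
preserves $\CL$. We may therefore use the notation of that section.

Let $M$ be invertible. The determinant of $U=M\ten_BS$ restricts to an
$H$-stable linear character of $P$. Since $U$ has rank $|E|$ prime to
$p$, there is a linear character $\lambda$ of $G$, trivial on $H$, such
that $P$ acts with determinant $1$ on $\CO_\lambda\ten_\CO U$. Tensoring
with $\CO_\lambda$ is given by an element of $\CL(B)$. After multiplying
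$M$ by this element, Proposition \ref{trivial} shows that $P$ acts
trivially on $U$.

Now $M$ is free over $\CO(1\times P)$, and
$M^{1\times P}\cong M\ten_{\CO P}\CO\cong U$. By Theorem \ref{weiss}, $M$
is a permutation module for the Sylow $p$-subgroup $P\times P$ of
$G\times G$. Thus $M$ lies in $\CT(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
Let $b$, $c$ be the identity elements of $B$, $C$. The bimodules $Bc$ and
$cB$ are perfect. We claim that
\begin{equation}\label{inverse}
cB\ten_BBc\sim C\qquad\text{and}\qquad Bc\ten_CcB\sim B\ .
\end{equation}
Recall that the bimodules $B$ and $C$ are Green correspondents with vertex
$\Delta P$. Thus $\Ind_{N\times N}^{G\times G}(C)$ is the direct sum of
$B$ and of modules with vertices of order less than $|P|$. Multiplying by
$b$ on both sides and applying Lemma \ref{negl}\,(ii) gives the second
relation.

For the first, we have $C\mid cBc$, and $cBc$ is a summand of
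$$c\,\CO G\,c=C\oplus c\,\CO[G\setminus N]\,c\ .$$
The last summand is a $C$-$C$-bimodule, so it is relatively
$(P\times P)$-projective. The stabiliser in $P\times P$ of
$g\in G\setminus N$ has order $|P\cap{}^gP|<|P|$. Hence all
indecomposable summands of $c\,\CO[G\setminus N]\,c$ have vertices of
order less than $|P|$, and are negligible. This proves (\ref{inverse}).

It follows that $X\mapsto cXc$ and $Y\mapsto Bc\ten_CY\ten_CcB$ induce
inverse isomorphisms between the monoids of $\sim$-classes. By Lemma
\ref{units} we obtain an isomorphism $\Pic^+(B)\cong\Pic^+(C)$.

Suppose that $X$ corresponds to $Y$. Then
$Y\mid\Res^{G\times G}_{N\times N}(X)$ and
$X\mid\Ind_{N\times N}^{G\times G}(Y)$. So a vertex-source pair $(Q,V)$
of $Y$ is also one of $X$, and $Q\leq P\times P$ because $Y$ is a
$C$-$C$-bimodule. By Lemma \ref{negl}\,(ii), both projections of $Q$ equal
$P$. As in \cite[Lemma 2.5]{LL}, any element of $G\times G$ conjugating
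$Q$ into $P\times P$ therefore lies in $N\times N$. Hence
$N_{G\times G}(Q)\leq N\times N$, and every vertex of $X$ contained in
$P\times P$ is a vertex of $Y$. Thus $Y$ is the Green correspondent of $X$
with respect to each of these vertices. This proves (i).

If $Y$ is invertible, then $V$ has rank one by Theorem \ref{normal}.
Conversely, suppose that $V$ has rank one. Since $Y$ is perfect, $V$ is
projective on restriction to $Q\cap(P\times1)$ and to $Q\cap(1\times P)$.
These subgroups are therefore trivial, and $Q$ is the graph of an
automorphism of $P$. Hence $\Ind_Q^{P\times P}(V)$ is the bimodule
$\CO P$ twisted by an algebra automorphism. By Mackey's formula, the
restrictions of $Y$ and $Y^*$ to the normal subgroup $P\times P$ are
direct sums of invertible $\CO P$-$\CO P$-bimodules.

Since $C\mid C\ten_{\CO P}C$, we have $Y\ten_CY^*\mid Y\ten_{\CO P}Y^*$.
So the restriction of $Y\ten_CY^*$ is again such a direct sum. By Lemma
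\ref{negl}\,(iii), applied to $\CO P$, it has no nonzero negligible
summand. But $Y\ten_CY^*\sim C$ by Lemma \ref{units}, and therefore
$Y\ten_CY^*\cong C$. Likewise $Y^*\ten_CY\cong C$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
We use the notation of Section \ref{secfield}. Since $[G_q:H_q]=2$, the
blocks $A_q$ and $B_q$ have the same identity element, and
$B_q=A_q\oplus A_q\phi$. We write $t_q$ also for its image in $B_q$. By
Proposition \ref{values}, $t_q^2$ is a unit of the local ring $Z(A_q)$.
Thus $t_q$ is a central unit of $B_q$ lying in $A_q\phi$, and
$$B_q=A_q\oplus A_qt_q\ .$$
In particular, $Z(A_q)\subseteq Z(B_q)$. The same holds for $r$.

Let $s=\pm q$ and $s'=\pm r$ be congruent to $1$ modulo $4$. Then
$(s-1)_2=(s'-1)_2=2^{n-1}$, so $s\equiv s'\pmod{2^n}$. Consequently
$(s^2+1)/2\equiv(s'^2+1)/2\pmod{2^n}$ and
$(s+1)/2\equiv(s'+1)/2\pmod{2^{n-1}}$. Now $|H_q|_2=2^n$, the characters
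$1$, $\St$, $\xi_i$ have odd degree, and $\chi_\lambda(1)_2=2$. Hence
$$\frac{w_\chi(s')}{w_\chi(s)}\in1+\frac{|H_q|}{\chi(1)}\,\CO$$
for every irreducible character $\chi$ of $A_q$.

Let $e_\chi$ be the central idempotent of $KH_q$ attached to $\chi$. The
element $\frac{|H_q|}{\chi(1)}e_\chi=\sum_h\chi(h^{-1})h$ lies in
$Z(A_q)$. Therefore
$$u=\sum_\chi\frac{w_\chi(s')}{w_\chi(s)}\,e_\chi$$
lies in $Z(A_q)$, and it is a unit there. Set $z=ut_q$. Then $z$ is
central in $B_q$, we have $B_q=A_q\oplus A_qz$, and
$z^2=\sum_\chi w_\chi(s')^2e_\chi$.

By Proposition \ref{facts}\,(iii), some $A_q$-$A_r$-bimodule $M_0$ induces
a Morita equivalence. The resulting character bijection preserves the
lengths in Proposition \ref{facts}\,(ii), so it preserves each of the four
types of characters. After twisting $M_0$ by an element of $\PGL_2(q^2)$
if necessary, it also preserves the numbering of $\xi_1$, $\xi_2$. By
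Proposition \ref{values}, the isomorphism $Z(A_q)\cong Z(A_r)$ induced by
$M_0$ then sends $z^2$ to $t_r^2$.

Use this isomorphism to identify the two centres with one ring $\Lambda$,
and set $\Lambda'=\Lambda[T]/(T^2-z^2)$. Then
$$B_q\cong\Lambda'\ten_\Lambda A_q\qquad\text{and}\qquad
B_r\cong\Lambda'\ten_\Lambda A_r\ .$$
The equivalence given by $M_0$ is $\Lambda$-linear. Hence
$\Lambda'\ten_\Lambda M_0$ induces a Morita equivalence between $B_q$ and
$B_r$. This proves (i).

Suppose that some Morita equivalence between $B_q$ and $B_r$ has an
endopermutation source. By Theorem \ref{puig}, there is an involution
$y\in G_r$ such that the principal blocks of $kC_{G_q}(\phi)$ and
$kC_{G_r}(y)$ are Morita equivalent. By Lemma \ref{cent}, the first has
two simple modules, and its Cartan matrix is twice the one in Proposition
\ref{facts}\,(iv). Thus $C_{G_r}(y)$ has no normal $2$-complement, and so
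$C_{G_r}(y)\cong C_2\times\PGL_2(r)$. If $q\not\equiv r\pmod4$, then the
off-diagonal Cartan invariants of the two blocks are $2^n$ and $4$, in
some order. Since $n\geq3$, this is a contradiction, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{index}]
We first note that if an indecomposable lattice $X$ has an
endopermutation source $V$, then every indecomposable summand of a
restriction of $X$ has an endopermutation source. Indeed, by Mackey's
formula, a source of such a summand is a summand of a restriction of a
conjugate of $V$.

Let $M$ induce a Morita equivalence between $B_3$ and $B_5$. Applying it
in the last factor gives a Morita equivalence between
$B=B_3^{\ten m}\ten_\CO B_5$ and $B_3^{\ten(m+1)}$. Permuting the factors
of the latter algebra therefore defines a homomorphism
$S_{m+1}\to\Pic(B)$.

A permutation fixing $m+1$ gives a bimodule induced by a group
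automorphism, which lies in $\CT(B)$. Any other permutation gives, after
reordering direct factors, the outer tensor product of $M$, $M^*$ and
$m-1$ copies of $B_3$. Its restriction to a suitable subgroup
$G_3\times G_5$ is a direct sum of copies of $M$. By Theorem
\ref{counter}\,(ii) and the first paragraph, it does not lie in $\CE(B)$.
Thus the inverse image of $\CE(B)$ in $S_{m+1}$ is exactly $S_m$. This
subgroup has index $m+1$, and it is not normal for $m\geq2$.
\end{proof}

\end{document}
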